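\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.4in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ml}{\mathcal{ML}}
\newcommand{\pml}{\mathcal{PML}}
\newcommand{\fpml}{\mathcal{FPML}}
\newcommand{\C}{\mathcal C}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\supp}{\mathrm{supp}}

\begin{document}
\title[Paths of filling laminations]{Connectivity of Spaces of Filling Laminations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that on every orientable surface of complexity at least two,
the set of filling projective measured laminations is path connected,
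and that any two ending laminations are joined by a path whose
subsurface projections are uniform unparametrized quasigeodesics. This
answers questions of Gabai and of Wright. We also show that the set of
filling projective measured laminations need not be locally connected.
\end{abstract}
\maketitle

\section{Introduction}

Much of what is known about mapping class groups comes from their
actions on two boundaries. One is Thurston's sphere $\pml$ of
projective measured laminations. The other is the Gromov boundary
$\partial\C$ of the curve graph $\C$, a graph which Masur and Minsky
\cite{MM1} proved to be hyperbolic.

The two are related through the set $\fpml\subset\pml$ of
\emph{filling} laminations, those which have positive intersection
number with every curve. By a theorem of Klarreich \cite{Kla},
forgetting the measure gives a quotient map $\fpml\to\partial\C$. Its
fibres are simplices of measures, and a fibre is a point exactly when
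the lamination is uniquely ergodic.

Gabai \cite{GabAF} proved that $\partial\C$ is path connected and
locally path connected, and deduced that $\fpml$ is connected
\cite{GabTop}. These results leave open how well a path of laminations
can be controlled. In this article we control first its transverse
measures, and then its subsurface projections. Throughout, $S$ is a
connected orientable surface of genus $g$ with $p$ punctures, and
$3g-3+p\geq 2$.

\begin{thm}\label{thm:main}
The space $\fpml(S)$ is path connected.
\end{thm}

This answers a question of Gabai (see \cite[Section~1.3]{BCH}). The
bound on the complexity is sharp, since in complexity one $\fpml$ is
the set of irrational points of a circle. Our second result answers a
question of Wright \cite[Question~1.6]{Wri}.

\begin{thm}\label{thm:wright}
There is a constant $D=D(S)$ so that any two points of $\partial\C(S)$
are joined by a path in $\partial\C(S)$ whose projection to the curve
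graph of every proper essential subsurface, annuli included, is an
unparametrized $D$--quasigeodesic.
\end{thm}

One might expect the local half of Gabai's theorem to lift to $\pml$
as well. It does not.

\begin{thm}\label{thm:local}
If $S$ is the five-times punctured sphere, then $\fpml(S)$ is not
locally connected.
\end{thm}

\subsection{Outline of proof}
We use the method by which Bestvina, Chaika and Hensel \cite{BCH}
connect points in the boundary of the free factor complex. They start
from a path which has bad points, and clear it from countably many
compact sets, one at a time. To remove a bad point they take a detour
of uncontrolled size. They then shrink it with a high power of a group
element which attracts the detour to the bad point and preserves the
two places that the detour has to connect.

In our setting the starting paths are edge paths of the curve graph,
drawn in $\pml$. No point of such a path is filling. The sets to be
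avoided are $K_c=\{\lambda: i(\lambda,c)=0\}$, where $c$ is a curve.
If $\alpha,\beta,\gamma$ are consecutive vertices, we join $\alpha$ to
$\gamma$ through curves that cross $\beta$, and apply a high power of
the Dehn twist about $\beta$. The twist fixes $\alpha$ and $\gamma$
and pulls the rest of the detour towards $\beta$. If $\beta\in K_c$ it
also preserves $K_c$. In this way an edge path can be moved off $K_c$
by an arbitrarily small amount, and in the limit we obtain paths in
$\fpml$.

The main difficulty is at the endpoints. A path which approaches a
lamination that is not uniquely ergodic may oscillate along its
simplex of measures. For the same reason, the paths of \cite{BCH} are
only known to converge after passing to the Gromov boundary. Our new
ingredient is that every \emph{ergodic} filling measure $\mu$ is the
limit in $\pml$ of an edge path (Theorem~\ref{thm:reach}). The
principle behind it is that a curve assembled from boundedly many
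pieces of curves near $\mu$ is again near $\mu$, unless it is much
shorter than they are. Reaching the vertices of each simplex is
enough, because simplices are path connected.

Section~\ref{sec:prelim} contains background.
Sections~\ref{sec:detours} and~\ref{sec:avoid} construct detours and
use them to avoid one set $K_c$. Section~\ref{sec:reach} treats
ergodic measures, and Section~\ref{sec:proof} proves
Theorem~\ref{thm:main}. In Section~\ref{sec:wright} we use finitely
many of the resulting paths as replacement rules in the mapping class
group, and prove Theorem~\ref{thm:wright}. The explicit computation
behind Theorem~\ref{thm:local} is in the appendix.

\subsection{Previous work}
Leininger and Schleimer \cite{LS} found a dense path connected subset
of $\fpml$ when $g\geq4$, or when $g\geq 2$ and $p\geq1$. Chaika and
Hensel \cite{CH} proved that the uniquely ergodic laminations form a
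path connected and locally path connected set when $g\geq5$, or when
$g\geq 2$ and $p\geq 1$. These are the results closest to
Theorem~\ref{thm:main}, and the contraction arguments of \cite{BCH}
build on them. They rely on point pushing and branched covers, and
they do not reach an arbitrary filling lamination. Gabai's question is
mentioned in passing in \cite{BCH}, but is not studied there. The idea
of avoiding the sets $K_c$ one after another is already in
\cite{GabAF}, where the limit is taken among unmeasured laminations.

The result closest to Theorem~\ref{thm:wright} is also due to Chaika
and Hensel \cite{CHthick}. In large genus they join thick laminations
by uniformly thick paths, which corresponds to endpoints with
uniformly bounded projections. The subdivision scheme in
Section~\ref{sec:wright} goes back to Bestvina and Mess \cite{BM}, and
was brought to curve graphs by Wright \cite{Wri}. Wright's theorem on
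spheres in $\C$ is the source of all our detours.

\subsection{Questions}
The following questions are left open.
\begin{enumerate}
\item Does local connectivity of $\fpml(S)$ fail for every $S$?
\item Is $\fpml(S)$ simply connected when $3g-3+p\geq 3$?
\item Which non-ergodic filling measures are limits of edge paths?
\end{enumerate}

\section{Surface preliminaries}\label{sec:prelim}
Here we fix notation and state the known results that we need. General
references are \cite{FLP,PH}.

\subsection{Measured laminations}
Give $S$ a complete hyperbolic metric of finite area. A \emph{curve}
is an isotopy class of essential, non-peripheral simple closed curves.
Let $\ml$ be the space of compactly supported measured geodesic
laminations, and let $i$ be the intersection number, which is
continuous. We say that $\lambda$ \emph{crosses} $\nu$ if
$i(\lambda,\nu)>0$.

Fix a finite set of curves $A=\{a_1,\dots,a_m\}$ for which
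\[ I:\ml\to\R^m,\qquad I(\lambda)=(i(\lambda,a_1),\dots,i(\lambda,a_m)) \]
is injective, and put $|\lambda|=\sum_j i(\lambda,a_j)$. The set
$\{|\lambda|\leq1\}$ is compact, and $|\lambda|$ agrees with
hyperbolic length up to a bounded factor. We embed $\pml$ in $\R^m$ by
$I(\lambda)/|\lambda|$ and write $\dist$ for the $\ell^1$ distance. We
often use the same letter for a lamination and its projective class.

\subsection{Filling laminations}
For a curve $c$ the set $K_c=\{\lambda\in\pml: i(\lambda,c)=0\}$ is
compact, and
\[ \fpml=\pml\setminus\bigcup_c K_c. \]
The following facts are standard consequences of the decomposition of
a measured lamination into minimal components.

\begin{lem}\label{lem:standard}
\begin{enumerate}
\item If $\nu\neq0$ is not filling, there is a curve $c$ so that no
curve with $i(\cdot,\nu)=0$ crosses $c$.
\item Let $x$ be a curve, and let $\lambda$ be a minimal lamination
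filling a component $W$ of $S-x$. A lamination which crosses $x$
crosses every nonzero measure on $\supp\,\lambda$.
\item If in (2) $W$ is the only component which is not a pair of
pants, then a measured lamination which does not cross $\lambda$ is
supported in $x\cup\supp\,\lambda$.
\end{enumerate}
\end{lem}

The map $\fpml\to\partial\C$ is continuous and surjective, and
preimages of compact sets are compact; see \cite{Kla} and
\cite[Section~1]{GabTop}.

\subsection{Ergodic measures and train tracks}
The transverse measures on the support of a filling lamination form
the cone on a finite dimensional simplex. The \emph{ergodic} measures
are those on the extreme rays. Intersection numbers detect them, in
the following sense.

\begin{thm}[{\cite[Section~6]{Wal}, see also \cite{LM}}]\label{thm:dominated}
Let $\mu$ be filling and ergodic, and let $\nu\in\ml$. If there is a
$C$ with $i(\nu,\gamma)\leq C\,i(\mu,\gamma)$ for all curves $\gamma$,
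then $\nu$ is a multiple of $\mu$.
\end{thm}

For a generic train track $\tau$, let $V(\tau)\subset\ml$ be the
convex cone of laminations that it carries. It is spanned by the
\emph{vertex cycles} of $\tau$, which are curves. There is a number
$N_0=N_0(S)$ which bounds the number of vertex cycles of a track, and
also the intersection number between a vertex cycle of $\tau$ and one
of a left, right or central split of $\tau$. This holds because there
are finitely many such configurations up to homeomorphism; compare
\cite[Section~4]{MM1}.

\begin{thm}[\cite{PH,Mos}]\label{thm:split}
If $\mu$ is filling, there are train tracks $\tau_0,\tau_1,\dots$
carrying $\mu$, each a split of the previous one, so that the
inclusions $V(\tau_{k+1})\subset V(\tau_k)$ are linear and
$\bigcap_kV(\tau_k)$ is the cone of transverse measures on
$\supp\,\mu$.
\end{thm}

\subsection{Dynamics of Dehn twists}
Let $T_x$ be the Dehn twist about a curve $x$. For $\lambda\in\ml$, a
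curve $\gamma$ and $j\in\Z$ we have \cite[Expos\'e~4]{FLP}
\begin{equation}\label{eq:twist}
\big|\,i(T_x^j\lambda,\gamma)-|j|\,i(\lambda,x)\,i(x,\gamma)\,\big|
\leq i(\lambda,\gamma).
\end{equation}
In particular, if $\lambda$ crosses $x$ then $T_x^j\lambda\to x$ in
$\pml$ as $|j|\to\infty$. For disjoint curves $x,y$ there is Ivanov's
version \cite[Lemma~4.2]{Iva}, which gives
\begin{equation}\label{eq:twotwists}
I(T_x^jT_y^k\lambda)=|j|\,i(\lambda,x)I(x)+|k|\,i(\lambda,y)I(y)+O(|\lambda|),
\end{equation}
with a constant depending only on $x$ and $y$. Finally, the hyperbolic
length of $T_x^j\gamma$ is a convex function of $j$, by Kerckhoff
\cite{Ker}.

\subsection{The curve graph}
The vertices of $\C$ are the curves, and distinct disjoint curves are
joined by an edge. This graph is connected and has infinite diameter.
We write $d$ for its metric. If $\alpha,\beta$ are adjacent then
$I(s\alpha+t\beta)=sI(\alpha)+tI(\beta)$, so the laminations
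$s\alpha+t\beta$ form a straight segment
$[\alpha,\beta]\subset\pml\subset\R^m$. We thus regard edge paths as
polygonal paths in $\pml$. An edge path lies in a $\dist$--ball as
soon as its vertices do.

Wright \cite[Theorem~1.1]{Wri} proved that the union of any three
consecutive spheres about a vertex spans a connected subgraph of $\C$.
We use this in the following form.

\begin{thm}[\cite{Wri}]\label{thm:spheres}
For every curve $o$ and every $r\geq0$, the curves $x$ with
$d(o,x)\geq r$ span a connected subgraph of $\C$.
\end{thm}

\section{Crossing curves, detours and admissible paths}\label{sec:detours}
In this section we introduce the paths that we will improve, and the
move that improves them.

\subsection{Crossing curves}
For a compact set $Z\subset\pml$, let $\C(Z)$ be the subgraph spanned
by the curves that cross every element of $Z$. Put
\[ Z^+=\{\lambda\in\pml: i(\lambda,\nu)=0\text{ for some }\nu\in Z\}. \]
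This is a compact set containing $Z$. Call a curve \emph{plain} if it
is nonseparating or bounds a twice punctured disc. The next lemma is a
variant of the argument of Kobayashi and Luo that $\C$ has infinite
diameter (see \cite{MM1}).

\begin{lem}\label{lem:push}
Every vertex $x$ of $\C(Z)$ has a plain neighbour in $\C(Z)$. If $x$
is plain, it has a plain neighbour in $\C(Z^+)$.
\end{lem}
\begin{proof}
Let $W$ be a component of $S-x$ which is not a pair of pants. It has
positive genus or contains two punctures of $S$, so it contains a
plain curve $y\neq x$. Let $\psi$ be a pseudo-Anosov of $W$, with
attracting lamination $\lambda$. The curves $\psi^ny$ are plain
neighbours of $x$ and converge to $\lambda$. Crossing every element of
a compact set is an open condition, so it is enough to check it for
$\lambda$.

By Lemma~\ref{lem:standard}(2), $\lambda$ crosses every element of
$Z$. Now let $x$ be plain, and suppose that $\nu'\in\pml$ does not
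cross $\lambda$. By Lemma~\ref{lem:standard}(3), $\nu'$ is supported
in $x\cup\supp\,\lambda$. Then $\nu'$ crosses every element of $Z$,
and so $\nu'\notin Z^+$.
\end{proof}

\begin{prop}\label{prop:crossing}
If $Z\subset\pml$ is finite, then $\C(Z)$ is infinite and connected.
\end{prop}
\begin{proof}
If all elements of $Z$ are filling then $\C(Z)=\C$. Otherwise there is
a curve $o\in Z^+$. By Lemma~\ref{lem:standard}(1) there is an
$r\geq1$ so that $\C(Z)$ contains all curves at distance at least $r$
from $o$. There are infinitely many of these, and by
Theorem~\ref{thm:spheres} they lie in one component of $\C(Z)$.

Put $Z_0=Z$ and $Z_{k+1}=Z_k^+$. By Lemma~\ref{lem:push}, any vertex
of $\C(Z)$ is joined within $\C(Z)$ to a vertex of $\C(Z_r)$. The set
$Z_r$ contains all curves within distance $r-1$ of $o$. As no curve
crosses itself, vertices of $\C(Z_r)$ have distance at least $r$
from~$o$.
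\end{proof}

\subsection{Detours}
\begin{defin}
Let $\alpha,\beta,\gamma$ be consecutive vertices of an edge path; we
allow $\alpha=\gamma$. A \emph{detour around $\beta$} is an edge path
of length at least two from $\alpha$ to $\gamma$, all of whose
interior vertices cross $\beta$.
\end{defin}

\begin{lem}[Shrinking a detour]\label{lem:shrink}
If $q$ is a detour around $\beta$, then so is $T_\beta^nq$. Suitably
parametrized, these paths converge uniformly to the path
$[\alpha,\beta]\cup[\beta,\gamma]$ as $n\to\infty$.
\end{lem}
\begin{proof}
The twist fixes $\alpha$, $\beta$ and $\gamma$. By \eqref{eq:twist},
the interior vertices of $T_\beta^nq$ converge to $\beta$. So the
first edge converges to $[\alpha,\beta]$, the last edge to
$[\beta,\gamma]$, and all other edges to the point $\beta$. Traverse
these other edges during a time interval which shrinks to the time at
which the original path visits $\beta$.
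\end{proof}

\subsection{Admissible paths}
\begin{defin}
A continuous path $P:[0,1]\to\pml$ is \emph{admissible} if
\begin{itemize}
\item $P(0)$ and $P(1)$ are filling, and
\item there is an increasing sequence $(t_n)_{n\in\Z}$ in $(0,1)$,
with limits $0$ and $1$, so that $P$ maps each $[t_n,t_{n+1}]$
affinely onto an edge of $\C$.
\end{itemize}
\end{defin}

\section{Avoiding a curve}\label{sec:avoid}
The purpose of this section is the following local statement.

\begin{thm}\label{thm:avoid}
Let $P$ be an admissible path, $c$ a curve, and $\epsilon>0$. There is
an admissible path $P'$ with the same endpoints so that
\begin{enumerate}
\item $\dist(P(t),P'(t))<\epsilon$ for all $t$, and
\item $P'$ is disjoint from $K_c$.
\end{enumerate}
\end{thm}

There is one obstruction to finding a detour that stays out of $K_c$.
Say that a curve $x$ \emph{separates $\beta$ from $c$} if it is
adjacent to both, and they lie in different components of $S-x$.

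\begin{lem}\label{lem:detour}
Let $\alpha,\beta,\gamma$ be consecutive vertices of an edge path.
Suppose that neither $\alpha$ nor $\gamma$ equals $c$ or separates
$\beta$ from $c$. Then there is a detour around $\beta$ whose interior
vertices all cross $c$.
\end{lem}
\begin{proof}
Let $W$ be the component of $S-\alpha$ containing $\beta$, and let
$\lambda$ be a minimal lamination filling $W$. It crosses $\beta$. The
curve $c$ either is a non-peripheral curve of $W$ or crosses $\alpha$,
and in both cases $\lambda$ crosses $c$. A curve of $W$ close to
$\lambda$ is therefore a neighbour of $\alpha$ in $\C(\{\beta,c\})$.
In the same way $\gamma$ has a neighbour there. Join the two
neighbours using Proposition~\ref{prop:crossing}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:avoid}]
Call an index $n$ \emph{bad} if $P(t_n)\in K_c$. As $K_c$ is compact
and does not contain the endpoints, there are finitely many bad
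indices. If there are none then $P$ misses $K_c$, since $i(\cdot,c)$
is linear on edges. So it suffices to lower the number of bad indices
by an arbitrarily small change of $P$.

We choose a bad vertex $\beta$ to which Lemma~\ref{lem:detour}
applies. If $c$ is a vertex of $P$, take $\beta=c$. Otherwise, for a
bad vertex $x$ let $H(x)$ be the component of $S-x$ not containing
$c$, or the empty set if $x$ is nonseparating. Take $\beta$ so that
the area of $H(\beta)$ is maximal. A vertex $x$ of $P$ separating
$\beta$ from $c$ would be bad, and $H(x)$ would contain both
$H(\beta)$ and $\beta$, and so have larger area. Hence there is no
such vertex.

Let $q$ be the detour given by Lemma~\ref{lem:detour}. Since
$i(\beta,c)=0$, the twist $T_\beta$ fixes $c$. The interior vertices
of $T_\beta^nq$ therefore cross $c$ for every $n$. Replace the two
edges at the chosen occurrence of $\beta$ by $T^n_\beta q$. This
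removes one bad index and creates none, and by
Lemma~\ref{lem:shrink} the change is as small as we like when $n$ is
large.
\end{proof}

\section{Reaching an ergodic measure}\label{sec:reach}
Throughout this section $\mu$ is filling and ergodic, and $|\mu|=1$.
Our goal is the following.

\begin{thm}\label{thm:reach}
There is an infinite edge path in $\C$ which converges to $\mu$ in
$\pml$.
\end{thm}

We first state the two ingredients and deduce the theorem from them.

\begin{prop}\label{prop:sequence}
There are curves $v_k$ which converge to $\mu$ in $\pml$ and satisfy
$i(v_k,v_{k+1})\leq N_0$.
\end{prop}

\begin{prop}\label{prop:join}
For all $N$ and $\epsilon>0$ there is a $\delta>0$ with the following
property. Any two curves $x,y$ in the $\delta$--ball about $\mu$ with
$i(x,y)\leq N$ are joined by an edge path in the $\epsilon$--ball
about $\mu$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:reach} assuming
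Propositions~\ref{prop:sequence} and~\ref{prop:join}]
By Proposition~\ref{prop:join} and connectivity of $\C$, we can join
$v_k$ to $v_{k+1}$ by an edge path within distance $\epsilon_k$ of
$\mu$, where $\epsilon_k\to0$. Concatenate these paths.
\end{proof}

\subsection{Vertex cycles: Proof of Proposition~\ref{prop:sequence}}
Approximating ergodic measures in this way is classical; compare
\cite{LM}. Take the tracks $\tau_k$ of Theorem~\ref{thm:split}. Let
$\|\cdot\|$ be the sum of the weights on $\tau_0$, a linear function
on $V(\tau_0)$. Write $\mu$ as a nonnegative combination of the vertex
cycles of $\tau_k$. One of the terms, say $s_kv_k$, has
$\|s_kv_k\|\geq\|\mu\|/N_0$.

Both $s_kv_k$ and $\mu-s_kv_k$ lie in $V(\tau_k)$ and have norm at
most $\|\mu\|$. If $\nu$ is an accumulation point of $s_kv_k$, then
$\nu\neq 0$, and both $\nu$ and $\mu-\nu$ are transverse measures on
$\supp\,\mu$. By ergodicity $\nu$ is a multiple of $\mu$. Hence
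$v_k\to\mu$ in $\pml$. The bound on $i(v_k,v_{k+1})$ holds by the
choice of $N_0$. \qed

\subsection{Curves of comparable size}
Note that $|x_k|\to\infty$ whenever curves $x_k$ converge to $\mu$,
since only finitely many curves have bounded size. Ergodicity will
enter through the next lemma.

\begin{lem}[Domination]\label{lem:domination}
Let $x_k,y_k$ be curves converging to $\mu$, let $s_k\geq0$, and put
$M_k=s_k|x_k|+|y_k|$. Suppose that $z_k$ are curves and $C$ is a
constant so that
\[ |z_k|\geq M_k/C\qquad\text{and}\qquad
i(z_k,\gamma)\leq C\big(s_k\,i(x_k,\gamma)+i(y_k,\gamma)+|\gamma|\big) \]
for all $k$ and all curves $\gamma$. Then $z_k\to\mu$ in $\pml$.
\end{lem}
\begin{proof}
The number $(s_k\,i(x_k,\gamma)+i(y_k,\gamma))/M_k$ is a convex
combination of $i(x_k,\gamma)/|x_k|$ and $i(y_k,\gamma)/|y_k|$, so it
tends to $i(\mu,\gamma)$. Also $|\gamma|/M_k\to0$. Thus any
accumulation point $\nu$ of $z_k/|z_k|$ satisfies
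$i(\nu,\gamma)\leq C^2i(\mu,\gamma)$ for all $\gamma$. Now apply
Theorem~\ref{thm:dominated}.
\end{proof}

The following lemma provides a large supply of curves that satisfy the
second inequality.

\begin{lem}[Normal form]\label{lem:normal}
Let $x_k,y_k$ be curves with $i(x_k,y_k)\leq N$, which for each $k$
are equal or cross. After passing to a subsequence, there are curves
$x,y$ and mapping classes $f_k$ with $f_kx=x_k$ and $f_ky=y_k$, and
for each curve $\beta$ there is a constant $C_\beta$, so that
\[ i(f_k\beta,\gamma)\leq C_\beta\big(i(x_k,\gamma)+i(y_k,\gamma)+|\gamma|\big) \]
for all $k$ and all curves $\gamma$.
\end{lem}
\begin{proof}
Realize all curves as geodesics. Call a graph in $S$ \emph{cellular}
if its complementary regions, its \emph{faces}, are discs or once
punctured discs. Since $I$ is injective, $A$ fills $S$, and so the
union $G_k$ of $x_k$, $y_k$ and the curves of $A$ is cellular. Let
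$\Gamma_k$ be a minimal cellular subgraph of $G_k$ containing
$x_k\cup y_k$. It has no vertex of valence one.

We bound the number of faces of $\Gamma_k$. If an edge of $\Gamma_k$
outside $x_k\cup y_k$ has two different faces on its sides, then both
are punctured, as otherwise the edge could be deleted. Hence each
component of $S-(x_k\cup y_k)$ either is a single face or contains
only punctured faces. The graph $x_k\cup y_k$ is connected and has
Euler characteristic at least $-N$, so its complement has at most
$N+2$ components. Thus $\Gamma_k$ has at most $N+2+p$ faces.

By Euler's formula, $\Gamma_k$ has boundedly many edges once vertices
of valence two are erased. So the triples $(\Gamma_k,x_k,y_k)$ fall
into finitely many classes under orientation preserving homeomorphisms
of $S$. After passing to a subsequence,
$(\Gamma_k,x_k,y_k)=f_k(\Gamma,x,y)$ for a fixed triple.

A curve $\beta$ is homotopic to a closed edge path in $\Gamma$, which
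runs over each edge at most $C_\beta$ times, say. The same is then
true of $f_k\beta$ in $\Gamma_k$. A generic nearby parallel copy of
the geodesic $\gamma$ misses the vertices of $G_k$, and meets $G_k$ in
at most $i(x_k,\gamma)+i(y_k,\gamma)+|\gamma|$ points. The inequality
follows.
\end{proof}

\begin{lem}\label{lem:comparable}
Proposition~\ref{prop:join} holds for pairs with
$1/N\leq|x|/|y|\leq N$. Moreover the edge path can be chosen of
positive length, even if $x=y$.
\end{lem}
\begin{proof}
Suppose not. Then there are such pairs $x_k,y_k\to\mu$ which are not
joined by an edge path of positive length in the $\epsilon$--ball. For
large $k$ they are not adjacent, so Lemma~\ref{lem:normal} applies.
Put $M_k=|x_k|+|y_k|$.

For $a_j,a_l\in A$ the numbers
$i(f_k^{-1}a_j,a_l)/M_k=i(a_j,f_ka_l)/M_k$ are bounded, by
Lemma~\ref{lem:normal}. After passing to a further subsequence,
$f_k^{-1}a_j/M_k$ converges to some $\nu_j\in\ml$ for each $j$. For
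every curve $\beta$ we then have
\[ \frac{|f_k\beta|}{M_k}\longrightarrow L(\beta):=\sum_j i(\beta,\nu_j). \]
The assumption on sizes gives $L(x),L(y)\geq 1/(N+1)$.

Consider the subgraph of $\C$ spanned by the curves with $L>0$. Its
vertices are those of the graphs $\C(\{\nu_j\})$ with $\nu_j\neq0$. By
Proposition~\ref{prop:crossing} these graphs are connected and have
infinitely many vertices in common. So there is an edge path $q$ of
positive length from $x$ to $y$ on whose vertices $L$ is positive.

For each of the finitely many vertices $\beta$ of $q$,
Lemmas~\ref{lem:normal} and~\ref{lem:domination} show that
$f_k\beta\to\mu$. For large $k$ the path $f_kq$ therefore lies in the
$\epsilon$--ball. It joins $x_k$ to $y_k$, a contradiction.
\end{proof}

\subsection{Curves of different sizes: Proof of
Proposition~\ref{prop:join}}
We may assume that $|x|\leq|y|$ and that $n=i(x,y)$ is positive. The
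plan is to twist $y$ about $x$ one step at a time, and to finish with
a shrunken detour.

By convexity of length, there is a choice of $T=T_x^{\pm1}$ so that
the hyperbolic length of $y_j=T^jy$ is nondecreasing for $j\geq0$.
Hence $|y|\leq\kappa|y_j|$ for a constant $\kappa$ which does not
depend on $x,y$ or $j$. Put $M_j=jn|x|+|y|$. By \eqref{eq:twist} we
have $jn|x|\leq|y_j|+|y|$, and so
\begin{equation}\label{eq:sizes}
\frac{M_j}{1+2\kappa}\leq|y_j|\leq M_j,\qquad
i(y_j,\gamma)\leq jn\,i(x,\gamma)+i(y,\gamma)
\end{equation}
for all curves $\gamma$. Moreover $M_j\leq M_{j+1}\leq(1+N)M_j$ and
$i(y_j,y_{j+1})=n^2$. So the intersection number and the ratio of the
sizes of $y_j$ and $y_{j+1}$ are bounded by
$N'=(1+2\kappa)(1+N)^2$.

Let $\delta'<\epsilon$ be given by Lemma~\ref{lem:comparable} for $N'$
and $\epsilon$. There is a $\delta<\delta'$ so that, if $x$ and $y$
lie in the $\delta$--ball about $\mu$, then all $y_j$ with $j\geq 0$
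lie in the $\delta'$--ball. Indeed, by \eqref{eq:sizes} a sequence of
counterexamples would contradict Lemma~\ref{lem:domination}. For such
$x$ and $y$, Lemma~\ref{lem:comparable} joins $y$ to every $y_j$
inside the $\epsilon$--ball.

Applied to the pair $x,x$, the same lemma gives a neighbour $z$ of $x$
in the $\epsilon$--ball. The component of $S-z$ containing $x$ also
contains a curve crossing $x$. So by Proposition~\ref{prop:crossing}
there is an edge path $q$ from $z$ to $y$ whose vertices other than
$z$ all cross $x$. The path $T^jq$ joins $z$ to $y_j$, and its
vertices other than $z$ converge to $x$ as $j\to\infty$. For large $j$
it lies in the $\epsilon$--ball. We have now joined $x$ to $z$, then
$z$ to $y_j$, and then $y_j$ to $y$. \qed

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}
We first join ergodic measures. The freedom to avoid a set $Q$ is only
needed for Corollary~\ref{cor:two}.

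\begin{thm}\label{thm:ergodic}
Let $\mu,\mu'\in\fpml$ be ergodic, and let
$Q\subset\fpml\setminus\{\mu,\mu'\}$ be a countable union of compact
sets. Then $\mu$ and $\mu'$ are joined by a path in
$\fpml\setminus Q$.
\end{thm}
\begin{proof}
By Theorem~\ref{thm:reach} and connectivity of $\C$, there is an
admissible path $P_0$ from $\mu$ to $\mu'$. Let $K_1,K_2,\dots$ list
all the sets $K_c$, together with nonempty compact sets whose union is
$Q$.

We choose admissible paths $P_n$ from $\mu$ to $\mu'$ inductively, so
that $\delta_n=\dist(P_n([0,1]),K_n)$ is positive and
\[ \sup_t\dist(P_{n}(t),P_{n-1}(t))\leq
2^{-n}\min\{1,\delta_1,\dots,\delta_{n-1}\}. \]
If $K_n=K_c$, this is possible by Theorem~\ref{thm:avoid}. If
$K_n\subset Q$ we take $P_n=P_{n-1}$, since the only filling points of
an admissible path are its endpoints.

The $P_n$ converge uniformly to a path $P_\infty$ in $\pml$ from $\mu$
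to $\mu'$. For $n\geq 1$ it stays within $\delta_n/2$ of $P_n$, and so
it misses $K_n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The simplex of measures on the support of a filling lamination is
contained in $\fpml$. Within it, the lamination can be joined to an
ergodic one. Now apply Theorem~\ref{thm:ergodic} with $Q=\emptyset$.
\end{proof}

The next section uses the following consequence, which is also stated
in \cite[Section~1]{GabTop}.

\begin{cor}\label{cor:two}
Any two points $\xi,\eta\in\partial\C$ are joined by two paths whose
images meet only in $\{\xi,\eta\}$.
\end{cor}
\begin{proof}
Choose ergodic measures on $\xi$ and $\eta$, join them in $\fpml$, and
project to get a path $P$ in $\partial \C$. The preimage $Q$ of
$P([0,1])\setminus\{\xi,\eta\}$ in $\fpml$ is a countable union of
compact sets. Theorem~\ref{thm:ergodic} gives the second path.
\end{proof}

\section{Paths with quasigeodesic projections}\label{sec:wright}
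In this section we prove Theorem~\ref{thm:wright}. Fix a base curve
$o\in A$, and a finite symmetric generating set $\Sigma$ of the
mapping class group $\Mod$, with $1\in\Sigma$. A \emph{path in $\Mod$}
is a sequence $(g_t)$ with $g_t^{-1}g_{t+1}\in\Sigma$. We write
$(x|y)_c$ for Gromov products on $\C\cup\partial\C$, and omit $c$ when
$c=o$. In this section $\delta$ is a constant for which
$(x|z)\geq\min\{(x|y),(y|z)\}-\delta$ always holds.

For an essential subsurface $Y$, let $d_Y(\cdot,\cdot)$ be the
diameter of the union of the projections to the curve graph of $Y$. A
map from an interval is an \emph{unparametrized $D$--quasigeodesic} if
the interval can be subdivided so that each piece has image of
diameter at most $D$, and the images of the division points form a
$(D,D)$--quasigeodesic. Up to a uniform change of $D$, this property
passes to subintervals and survives bounded perturbations.

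We use four results of Masur and Minsky \cite{MM2}; see also
\cite{BHS}. For a proper subsurface $Y$, let $c_Y$ be a boundary curve
of $Y$.
\begin{enumerate}
\item[(a)] For each $f\in\Mod$, $d_Y(A,fA)$ is bounded independently
of $Y$.
\item[(b)] (Bounded geodesic image.) There is an $M$ so that
$d_Y(x,y)\leq M$ whenever $x,y\in\C\cup\partial\C$ satisfy
$(x|y)_{c_Y}\geq M$.
\item[(c)] (Hierarchy paths.) There is a $D_0$ so that any two
elements of $\Mod$ are joined by a path $(g_t)$ which is a
$D_0$--quasigeodesic, and for which the projection of $(g_tA)$ to
every $Y$, including $S$, is an unparametrized $D_0$--quasigeodesic.
\item[(d)] (Distance formula.) For each $R$, only finitely many
$f\in\Mod$ satisfy $d_Y(A,fA)\leq R$ for all $Y$, including $S$.
\end{enumerate}
In (b), the case of boundary points follows from that of curves: if
$x_n\to\xi$, then Hausdorff limits of the $x_n$ contain the lamination
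$\xi$ by \cite{Kla}, so the projections of $x_n$ and $\xi$ are
eventually uniformly close.

The main step is to follow a path in $\Mod$ by a path at infinity.

\begin{prop}\label{prop:shadow}
There is a constant $B$ with the following property. For every path
$(g_t)_{t\in\Z}$ in $\Mod$ there is a continuous map
$f:\R\to\partial\C$ so that, for all $t\in\R$ and all proper $Y$, the
element $g=g_{\lfloor t\rfloor}$ satisfies
\[ d_Y(gA,f(t))\leq B\qquad\text{and}\qquad (go\,|\,f(t))\geq d(o,go)-B. \]
\end{prop}
\begin{proof}
\emph{Step 1: Finitely many paths at infinity.}
Fix distinct $\zeta_1,\zeta_2\in\partial\C$. Give each $g\in\Mod$ a
\emph{label} $j\in\{1,2\}$ for which
$(g^{-1}o\,|\,\zeta_j)\leq(\zeta_1|\zeta_2)+\delta$. If $s\in\Sigma$,
and $g$ and $gs$ have labels $j$ and $k$, then $x=g^{-1}o$ satisfies
\begin{equation}\label{eq:labels}
(x|\zeta_j)\leq C_0,\qquad (x|s\zeta_k)\leq C_0,
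\end{equation}
where $C_0=(\zeta_1|\zeta_2)+\delta+\max_{s\in\Sigma}d(o,so)$.

For each triple $(s,j,k)$ choose two paths from $\zeta_j$ to
$s\zeta_k$ as in Corollary~\ref{cor:two}. There is a constant $C_1$ so
that, for every curve $x$ satisfying \eqref{eq:labels}, one of the two
paths has $(x|\zeta)\leq C_1$ at all of its points $\zeta$. Otherwise,
by compactness, a sequence of such curves would converge to a point on
both paths. That point is an endpoint, which contradicts
\eqref{eq:labels}.

\smallskip
\emph{Step 2: Replacement rules.}
Put $R=2C_1+2\delta+1$. We claim that there are $u_1,u_2\in\Mod$, and
for each chosen path $P$ from $\zeta_j$ to $s\zeta_k$ a path
\[ u_j=h_0,\ h_1,\ \dots,\ h_l=su_k\qquad(l\geq1) \]
in $\Mod$, so that each of its vertices $h$ has $(ho\,|\,\zeta)\geq R$
for some $\zeta$ on $P$.

To see this, take $R'$ much larger than $R$. The orbit of $o$ is
coarsely dense in $\C$, so we can choose $u_j$ with
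$(su_jo\,|\,s\zeta_j)\geq R'$ for all $s\in\Sigma$. Subdivide $P$ so
that consecutive division points have Gromov product at least $R'$.
For each division point $\zeta$ choose an $h$ with
$(ho\,|\,\zeta)\geq R'$, using $u_j$ and $su_k$ at the ends. Join
consecutive choices by hierarchy paths. Their images in $\C$ stay
uniformly close to geodesics, so only a bounded amount is lost from
$R'$. This proves the claim.

Let $\Phi\subset\Mod$ be the finite set of vertices of all these
paths. Suppose that $x=g^{-1}o$ has Gromov product at most $C_1$ with
all points of $P$, and that $h$ is a vertex of the corresponding path.
Then $(x|ho)\leq C_1+\delta$ and $d(o,ho)\geq R$. Therefore
\begin{equation}\label{eq:progress}
d(o,gho)=d(x,o)+d(o,ho)-2(x|ho)\geq d(o,go)+1.
\end{equation}

\smallskip
\emph{Step 3: Iteration.}
We define maps $f_n:\R\to\Mod$. Each is constant on the members of a
locally finite partition into half-open intervals, and its consecutive
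values form a path in $\Mod$. Put $f_0(t)=g_{\lfloor t\rfloor}$.
Suppose that $f_n$ has the value $g$ on an interval $J$ and the value
$gs$ on the next one, with labels $j$ and $k$. Select the path $P$
given by Step~1 for $x=g^{-1}o$. Cut $J$ into $l$ intervals, and let
$f_{n+1}$ take the values $gh_0,\dots,gh_{l-1}$ on them. The next
value of $f_{n+1}$ is $gsu_k=gh_l$, so we again have a path.

For each $t$ we have $f_n(t)^{-1}f_{n+1}(t)\in\Phi$. By
\eqref{eq:progress}, the distance from $o$ to $f_n(t)o$ grows by at
least one at each step. So a geodesic from $o$ to $f_n(t)o$, followed
by the points $f_{n+1}(t)o,f_{n+2}(t)o,\dots$, is a uniform
quasigeodesic ray. Let $f(t)$ be its endpoint. By stability of
quasigeodesics there is a uniform $C_2$ with
\[ (f_n(t)o\,|\,f(t))\geq d(o,f_n(t)o)-C_2\geq n-C_2. \]
For $n=0$ this gives the second inequality of the proposition. It also
shows that $f$ is continuous, because $f_n(t')$ and $f_n(t)$ differ by
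an element of $\Sigma$ when $t'$ is near $t$.

Finally fix $t$ and $Y$, and let $n_0$ minimize $d(f_n(t)o,c_Y)$. Then
$d(f_n(t)o,c_Y)\geq|n-n_0|/2$ for all $n$. So there is a uniform $n_1$
for which (b) applies to the pair $f_{n_0+n_1}(t)o,\ f(t)$, and also
to the pair $f_0(t)o,\ f_{n_0-n_1}(t)o$ if $n_0\geq n_1$. There remain
at most $2n_1$ steps, each given by an element of $\Phi$. By (a) their
contribution to $d_Y$ is uniformly bounded. This gives the first
inequality.
\end{proof}

The next lemma is well known. We include the limiting argument for
completeness.

\begin{lem}\label{lem:line}
For distinct $\xi^-,\xi^+\in\partial\C$ there is a path
$(g_t)_{t\in\Z}$ in $\Mod$ with $g_to\to\xi^\pm$ as $t\to\pm\infty$,
each finite subpath of which is part of a hierarchy path.
\end{lem}
\begin{proof}
Choose $h_n^\pm\in\Mod$ with $h_n^\pm o\to\xi^\pm$, and hierarchy
paths $H_n$ from $h_n^-$ to $h_n^+$. We claim that for each $R$, the
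set of all vertices $g$ of all $H_n$ with $d(o,go)\leq R$ is finite.

If $d(o,c_Y)\geq R+M$, then (b) bounds $d_Y(A,gA)$. For the other $Y$,
(b) bounds $d_Y(h_n^\pm A,h_{n_0}^\pm A)$ for $n\geq n_0=n_0(R)$. By
(a), $d_Y(A,h_n^\pm A)$ is then bounded independently of $n$ and of
these $Y$, and by (c) so is $d_Y(A,gA)$. The claim follows from (d).

Since $\xi^-\neq\xi^+$, there is an $R$ for which every $H_n$ has such
a vertex. Give it index $0$, and pass to a pointwise limit $(g_t)$.
This is a quasigeodesic, so it leaves every finite set, and by the
claim $d(o,g_to)\to\infty$ as $|t|\to\infty$. For $\pm t\geq0$ and all
large $n$, the curve $g_to$ is uniformly close to a geodesic from
$g_0o$ to $h_n^\pm o$. Hence $g_to\to\xi^\pm$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:wright}]
We may assume that the two points $\xi^\pm$ are distinct. Apply
Proposition~\ref{prop:shadow} to the path of Lemma~\ref{lem:line}. By
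the second inequality, $f$ extends continuously to $[-\infty,\infty]$
with $f(\pm\infty)=\xi^\pm$.

Let $Y$ be proper. By (b) there is a $T$ so that
$d_Y(g_to,\xi^\pm)\leq M$ for $\pm t\geq T$. By the first inequality,
the projections of $f([T,\infty])$ and $f([-\infty,-T])$ have
uniformly bounded diameter. On $[-T,T]$, the projection of $f$ is
within $B$ of that of a subpath of a hierarchy path. None of the
bounds depends on $Y$, $T$ or $\xi^\pm$.
\end{proof}

\appendix
\section{Explicit walls on the five-times punctured sphere}
In this appendix we prove Theorem~\ref{thm:local}. Let $S$ be the
five-times punctured sphere and let $e=[\alpha,\beta]$ be an edge of
$\C$. The two curves cut $S$ into twice punctured discs
$D_\alpha,D_\beta$ and a once punctured annulus $E$.

\subsection{Coordinates}
We use Dehn--Thurston coordinates \cite{FLP,PH} on the part of $\pml$
where $i(\lambda,\alpha)>i(\lambda,\beta)>0$. Scale $\lambda$ so that
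$i(\lambda,\beta)=2$ and $i(\lambda,\alpha)=2r$, where $r>1$.
Represent it by a measured foliation transverse to $\alpha$ and
$\beta$. The transverse measure identifies $\alpha$ with $\R/2r\Z$ and
$\beta$ with $\R/2\Z$, in such a way that the following hold.
\begin{itemize}
\item In $E$, the leaf through $0\in\alpha$ ends at the puncture.
Leaves join $x\in\alpha$ to $-x\in\alpha$ for $0<|x|<r-1$, and to
$x-r\in\beta$ for $r-1<x<r+1$.
\item In $D_\alpha$, leaves join $x$ to $2u-x$. Those through $u$ and
$u+r$ end at the punctures.
\item In $D_\beta$, leaves join $x$ to $2v-x$. Those through $v$ and
$v+1$ end at the punctures.
\end{itemize}
Here $u,v\in\R$ are the twist parameters, and $(r,u,v)$ are continuous
coordinates. The twist $T_\alpha$ changes $u$ by $\pm2r$, and
$T_\beta$ changes $v$ by $\pm2$. A lamination with $|u|\leq 2r$ and
$|v|\leq 2$ has size $O(r)$. So \eqref{eq:twotwists} gives
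\begin{equation}\label{eq:position}
I(\lambda)=|u|\,I(\alpha)+|v|\,I(\beta)+O(r).
\end{equation}
Implied constants in this appendix depend only on $e$.

Let $\bar u\in[0,r)$ be the remainder of $u$ modulo $r$. For $1<r<2$
define
\[ \varphi(r,\bar u)=\begin{cases}
\bar u & 0\leq\bar u\leq r-1,\\
2\bar u-r+1 & r-1\leq\bar u\leq1,\\
\bar u-r+2 & 1\leq\bar u<r.
\end{cases} \]
This is a continuous function with values in $[0,2]$.

\begin{lem}[Walls]\label{lem:walls}
If $\lambda$ is filling and $r>1$, then $u/r\notin\Z$. If moreover
$r<2$, then $v-\varphi(r,\bar u)\notin\Z$.
\end{lem}
\begin{proof}
If a leaf joins two punctures, the boundary of its neighbourhood is a
curve which does not cross $\lambda$. If $u/r\in\Z$, the leaf through
$0\in\alpha$ is such a leaf.

Now let $1<r<2$. If $\bar u\leq r-1$, the leaf from the puncture of
$D_\alpha$ at $\bar u+r\in(r-1,r+1)$ reaches $\beta$ at $\bar u$. If
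$r-1\leq\bar u\leq1$, the leaf from the puncture of $E$ passes through
$D_\alpha$, returns at $2\bar u\in(r-1,r+1)$, and reaches $\beta$ at
$2\bar u-r$. If $\bar u\geq1$, the leaf from the puncture of
$D_\alpha$ at $\bar u\in(r-1,r+1)$ reaches $\beta$ at $\bar u-r$. In
each case the point reached is congruent to $\varphi(r,\bar u)$ modulo
$1$. If it is also congruent to $v$, the leaf ends at a puncture of
$D_\beta$.
\end{proof}

\subsection{Trapped paths}
\begin{lem}\label{lem:trap}
Let $\ell$ be the length of the segment $e$, and $w$ its midpoint. For
every $\eta>0$ there is a $\delta>0$ with the following property.
Suppose that a path in $\fpml$ stays within $\ell/100$ of $w$, and
starts at a point $\lambda$ with $\dist(\lambda,w)<\delta$ and
$i(\lambda,\alpha)>2\,i(\lambda,\beta)$. Then it stays within $\eta$
of $e$.
\end{lem}
\begin{proof}
Let $J$ be the value of $|u|/r$ at $\lambda$. As $\delta\to0$ we have
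$r/|\lambda|\to0$, since $i(w,\alpha)=0$. By \eqref{eq:position} the
class of $|u|\alpha+|v|\beta$ then tends to $w$, and so $J\to\infty$.
We may thus assume that $J$ is as large as we like.

Initially $r>2$. Consider the path up to the first time that $r=5/4$,
or the whole path if there is no such time. By Lemma~\ref{lem:walls},
on this part $u/r$ stays between two consecutive integers. By
\eqref{eq:position} the path stays within $O(1/J)$ of the point
$|u|\alpha+|v|\beta$ of $e$. So it is enough to show that $r$ never
reaches $5/4$.

For large $J$ this point of $e$ is within $\ell/50$ of $w$. This means
that
\[ \sigma:=\frac{|u|\,|\alpha|}{|v|\,|\beta|}\in
\Big[\frac{12}{13},\frac{13}{12}\Big]. \]
In particular $1/|v|=O(1/J)$. If $r$ reaches $5/4$, there is a subpath
on which $r$ goes from $7/4$ to $5/4$ and stays between these values.
By Lemma~\ref{lem:walls}, $v$ changes by at most $3$ along it.
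Meanwhile $|u|$ is multiplied by $5/7+O(1/J)$. Hence $\sigma$ is
multiplied by $5/7+O(1/J)$. This is impossible for large $J$, because
$5/7<(12/13)^2$.
\end{proof}

The lamination in the following proof is built like the non-uniquely
ergodic examples of Gabai \cite{GabAF} and of Leininger, Lenzhen and
Rafi \cite{LLR}.

\begin{proof}[Proof of Theorem~\ref{thm:local}]
List the curves as $c_0,c_1,\dots$. We construct an edge path
$\gamma_0,\gamma_1,\dots$ and closed balls $B_n\subset\pml$ of radius
at most $2^{-n}$, centred at the midpoints $w_n$ of the edges
$e_n=[\gamma_n,\gamma_{n+1}]$. Start with any edge $e_0$, and let
$\ell$ be its length.

Given $e_n$ and $B_n$, let $\delta_n$ be provided by
Lemma~\ref{lem:trap} for $\alpha=\gamma_n$, $\beta=\gamma_{n+1}$ and
$\eta=2^{-n}$. Take a neighbour $\gamma'$ of $\gamma_{n+1}$ which
crosses $\gamma_n$, and put $\gamma_{n+2}=T_{\gamma_n}^k\gamma'$.
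Choose $k$ so large that $\gamma_{n+2}\notin\{c_0,\dots,c_n\}$, that
$\dist(\gamma_{n+2},\gamma_n)\leq2^{-n-2}\ell$, and that $w_{n+1}$
lies in the interior of $B_n$ and at distance less than $\delta_n$
from $w_n$.

On this surface any two distinct neighbours of $\gamma_{n+1}$ cross.
So $w_{n+1}$ crosses $\gamma_n$, and every $c_j$ with $j\leq n$ other
than $\gamma_{n+1}$. It does not cross $\gamma_{n+1}$. We can
therefore choose $B_{n+1}\subset B_n$ so small that every
$\lambda\in B_{n+1}$ crosses these $c_j$, and satisfies
$\dist(\lambda,w_n)<\delta_n$ and
$i(\lambda,\gamma_n)>2\,i(\lambda,\gamma_{n+1})$.

Let $\mu$ be the point common to all $B_n$. It is filling, as a given
curve cannot equal both $\gamma_{n+1}$ and $\gamma_{n+2}$. The edges
$e_n$ have length at least $\ell/2$, and they converge to a segment
$e_\infty\subset\R^m$. Consider a path in $\fpml$ which starts at
$\mu$ and stays within $\ell/400$ of it. Lemma~\ref{lem:trap} applies
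to $e_n$ for all large $n$, so the path lies in $e_\infty$.

Since $\fpml$ is dense in the three-sphere $\pml$, no neighbourhood of
$\mu$ in $\fpml$ is contained in a segment. Thus $\fpml$ is not
locally path connected. It is a $G_\delta$ subset of $\pml$, hence
completely metrizable. By the Mazurkiewicz--Moore--Menger theorem, a
locally connected completely metrizable space is locally path
connected. So $\fpml$ is not locally connected.
\end{proof}

\end{document}
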